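\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\pr}{pr}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
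\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}

\title[Arithmetic QUE for complex hyperbolic quotients]
{Arithmetic quantum unique ergodicity\\ for complex hyperbolic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a compact congruence complex hyperbolic quotient of any dimension, the Liouville measure is the only semiclassical measure of Hecke eigenfunctions. We also prove equidistribution of nondegenerate Hecke--Maass forms on compact congruence quotients of $\PSL_N(\mathbb R)$ for every $N\geq 3$.

The main step is to rule out concentration on totally geodesic submanifolds of small codimension. For this we construct an amplifier on the building of $\PGL_N$ which is adapted to the submanifold and is not a Hecke operator. Measure rigidity then finishes the proof.
\end{abstract}

\maketitle

\addtocounter{section}{1}

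On a compact connected Riemannian manifold $(M,g)$, take normalized eigenfunctions of growing frequency:
\begin{equation}\label{e:eig}
-\Delta_g u_j=\lambda_j^2u_j,\qquad \|u_j\|_{L^2(M)}=1,\qquad \lambda_j\to\infty .
\end{equation}
The measure $|u_j|^2\,d\vol_g$ tells where a quantum particle in the state $u_j$ is likely to be found. Its phase space refinement converges along subsequences to probability measures on the cosphere bundle $S^*M$, called \emph{semiclassical measures}. The central question about them is the Quantum Unique Ergodicity (QUE) conjecture of Rudnick--Sarnak~\cite{RS}:
\begin{conj}
If $(M,g)$ has negative sectional curvature, then the Liouville measure is its only semiclassical measure.
\end{conj}

For general eigenfunctions one knows restrictions on the possible limits. They have positive entropy~\cite{An}, and on surfaces they have full support~\cite{DJ,DJN}. Our starting point is the work of Athreya--Dyatlov--Miller~\cite{ADM} on compact complex hyperbolic quotients. They showed that the support contains $S^*\Sigma$ for some compact totally geodesic complex submanifold $\Sigma$, conjectured that it is all of $S^*M$, and singled out concentration on finitely many sets $S^*\Sigma$ as the scenario to exclude. Kim--Miller~\cite{KM} proved the real hyperbolic analog of their theorem.

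Arithmetic quotients carry Hecke operators, and for joint eigenfunctions one can aim at the conjecture itself. Lindenstrauss~\cite{Li} proved it for compact congruence surfaces, using the entropy bound of Bourgain--Lindenstrauss~\cite{BL}. Silberman--Venkatesh~\cite{SV1,SV2} treated quotients of $\PGL_N(\mathbb R)$ coming from division algebras of \emph{prime} degree~$N$. Shem-Tov--Silberman~\cite{SS1} treated hyperbolic 3-manifolds. For hyperbolic 4-manifolds they reduced the conjecture to excluding concentration on totally geodesic hypersurfaces~\cite{SS2}, and de Faveri--Shem-Tov~\cite{FS} proved equidistribution for a family of lifts.

These arguments amplify with a Hecke operator. This works when the subgroups on whose orbits mass might concentrate are small (see~\cite{Ma,SS2}). On complex hyperbolic space $\CH^n$ there are three obstacles:
\begin{enumerate}
\item The stabilizer $\Un(n-1,1)\times \Un(1)$ of a complex hypersurface is large. The basic Hecke operator at a prime of norm $q$ sums over about $q^n$ points, and about $q^{n-1}$ of them stay on the hypersurface. A typical eigenvalue has size only $q^{n/2}$.
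\item The centralizer of the geodesic flow contains $\Un(n-1)$, so the same problem appears in the entropy bound, even if $M$ has no totally geodesic submanifolds.
\item The Hecke eigenvalues can be far from tempered, so no bound of Ramanujan type is available.
\end{enumerate}

We overcome these by giving up the requirement that the amplifier be a Hecke operator. The points which stay on the submanifold contribute a Hecke operator of its stabilizer. That operator can be computed in two ways, using superlattices or sublattices, and comparing the two answers eliminates it. What remains is a formula for the value of an eigenfunction at one point in terms of its values at points which, up to a small error, lie off the submanifold. The only property of the eigenvalues that we need is the symmetry coming from adjoints. See the beginning of~\S\ref{s:local} for an outline.

\subsection{Setting and equidistribution on the base}\label{s:setting}

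Let $F$ be a totally real number field and $N\geq3$. Let $\bG$ be an anisotropic $F$-form of $\PGL_N$ which is compact at all archimedean places of $F$ except one. Denote by $G$ the identity component of the group of points at the remaining place, and put $G_F:=\bG(F)\cap G$. If $K_f\subset\bG(\mathbb A_f)$ is a compact open subgroup of the finite adelic points, then $\Gamma:=G_F\cap K_f$ is a cocompact lattice in~$G$. We assume that it is torsion free, take a maximal compact subgroup $K\subset G$, and put
$$
M:=\Gamma\backslash G/K .
$$
When $N=n+1$ and $G=\PU(n,1)$, we call $M=\Gamma\backslash\CH^n$ a \emph{compact congruence complex hyperbolic quotient}. Every cocompact arithmetic lattice in $\PU(n,1)$ is commensurable to such a~$\Gamma$. This includes the lattices whose quotients have infinitely many totally geodesic complex hypersurfaces, see~\cite[\S3.6]{ADM}.

To define Hecke operators, let $\cV:=G_FK_f/K_f$, with base point~$o$. Then
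$$
\Gamma\backslash G=G_F\backslash(G\times\cV).
$$
For a prime $p$ of $F$, denote by $\cO_p\subset F_p$ the ring of integers, by $\varpi$ a uniformizer, and by $q=q_p$ the norm of~$p$. We call $p$ \emph{admissible} if $G_FK_f\,\bG(F_p)=G_FK_f$ and there is an isomorphism $\bG\simeq\PGL_N$ over $F_p$ under which $K_f=\PGL_N(\cO_p)\times K^p$. By strong approximation, this holds for almost all primes which split completely in a suitable number field. In particular, admissible primes have positive lower density.

For admissible $p$ we have $\cV=\cV_p\times\cV^p$, where $\cV_p$ is the set of homothety classes of lattices in~$F_p^N$. Define
\begin{equation}\label{e:T}
T_if(\Lambda):=\sum_{\Lambda\subset\Lambda'\subset\varpi^{-1}\Lambda,\ [\Lambda':\Lambda]=q^i}f(\Lambda'),\qquad 0\leq i\leq N .
\end{equation}
Acting in the variable in $\cV_p$, this gives commuting operators $T_{i,p}$ on $\Gamma\backslash G$ and on~$M$. They commute with the right action of $G$, and $T_{i,p}^*=T_{N-i,p}$.

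We fix a set $\cP$ of admissible primes of positive lower density. A \emph{Hecke eigenfunction} is a joint eigenfunction of all $T_{i,p}$ with $p\in\cP$. Each eigenspace of $\Delta_g$ has an orthonormal basis of Hecke eigenfunctions.

\begin{theo}\label{t:base}
Let $M$ be a compact congruence complex hyperbolic quotient of complex dimension $n\geq2$, and let $u_j$ be Hecke eigenfunctions satisfying~\eqref{e:eig}. Then $|u_j|^2\,d\vol_g$ converges weak-* to $\vol_g/\vol_g(M)$.
\end{theo}

\subsection{Equidistribution in phase space}

Let $\Op_h$ be a semiclassical quantization on $M$ and put $h_j:=\lambda_j^{-1}$. The sequence $u_j$ has semiclassical measure $\mu$ if
$$
\langle\Op_{h_j}(b)u_j,u_j\rangle_{L^2(M)}\to\int b\,d\mu\qquad\text{for all }b\in C_c^\infty(T^*M).
$$
Every sequence has a subsequence for which this holds. The limit is a probability measure on $S^*M$, invariant under the geodesic flow, and its pushforward to $M$ is the limit of $|u_j|^2\,d\vol_g$; see~\cite[Chapter~5]{Zw}. Thus Theorem~\ref{t:base} follows from our main result:

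\begin{theo}\label{t:que}
Let $M$ be a compact congruence complex hyperbolic quotient of complex dimension $n\geq 2$. Then the only semiclassical measure of Hecke eigenfunctions on $M$ is the Liouville measure.
\end{theo}

\noindent\textbf{Remarks.} 1. The conclusion extends to eigenfunctions which are sums of a bounded number of orthogonal Hecke eigenfunctions with the same Laplace eigenvalue. Indeed, their semiclassical measures are bounded by a multiple of the Liouville measure, which is ergodic. So QUE holds for all eigenfunctions on $M$ if the multiplicities of the Laplacian are bounded.

\noindent 2. The Hecke operators are essential to the proof. We do not prove QUE, or the full support conjectures of~\cite{ADM}, for arbitrary eigenfunctions or for nonarithmetic manifolds. We also obtain no rate of equidistribution.

\subsection{A result in higher rank}

The same amplifier removes the primality assumption from the theorem of Silberman--Venkatesh~\cite{SV2}.

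\begin{theo}\label{t:higher}
Let $G=\PSL_N(\mathbb R)$ with $N\geq3$, and let $M$ be as in~\S\ref{s:setting}. Let $u_j\in L^2(M)$ be normalized Hecke eigenfunctions which are also joint eigenfunctions of the invariant differential operators, with spectral parameters $\nu_j\to\infty$. Assume that every limit point of $\nu_j/|\nu_j|$ is regular. Then $|u_j|^2\,d\vol_g$ converges weak-* to $\vol_g/\vol_g(M)$.
\end{theo}

\subsection{Structure of the paper}

\begin{itemize}
\item \S\ref{s:quotients} collects facts about Hecke operators and lifts semiclassical measures to $\Gamma\backslash G$;
\item \S\ref{s:classify} uses measure rigidity to reduce equidistribution to two nonconcentration properties;
\item \S\ref{s:global} derives these properties, and thus the theorems above, from the key statement, Proposition~\ref{p:key};
\item \S\ref{s:local} proves Proposition~\ref{p:key}.
\end{itemize}

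\section{Arithmetic quotients}\label{s:quotients}

We identify a measure on $\Gamma\backslash G$ with its $\Gamma$-invariant lift to~$G$.

\subsection{Integral structure}\label{s:integral}

Let $\mathfrak g$ be the Lie algebra of $\bG$ over~$F$, and put $D:=\dim_{\mathbb Q}\mathfrak g$. The space $\mathfrak g\otimes_{\mathbb Q}\mathbb R$ is the sum of $\Lie(G)$ and the Lie algebras of the compact factors; fix a Euclidean norm on it. Fix an $\cO_F$-lattice $\mathfrak g_{\mathbb Z}\subset\mathfrak g$ which is closed under brackets and whose completion is $K_f$-invariant. For all but finitely many admissible~$p$,
\begin{equation}\label{e:sl}
q_p\text{ is odd},\qquad \mathfrak g_{\mathbb Z}\otimes_{\cO_F}\cO_p=\mathfrak{sl}_N(\cO_p).
\end{equation}
Indeed, for large $p$ every $\PGL_N(\cO_p)$-invariant lattice in $\mathfrak{sl}_N(F_p)$ is a multiple of $\mathfrak{sl}_N(\cO_p)$, and the Killing form is unimodular on both lattices in~\eqref{e:sl}. We remove the exceptional primes from~$\cP$.

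For $\gamma\in G_F$, let $\den(\gamma)$ be the least positive integer $d$ with $d\Ad(\gamma)\mathfrak g_{\mathbb Z}\subset\mathfrak g_{\mathbb Z}$. If $\gamma$ lies in a compact subset of~$G$, then $\Ad(\gamma)$ is bounded on $\mathfrak g\otimes\mathbb R$. Hence a compact subset of $G$ contains only finitely many $\gamma$ with a given denominator.

\begin{lemm}\label{l:count}
For each compact $\Omega\subset G$ there exists $C_\Omega$ such that for all $v,v'\in\cV$
$$
\#\{\gamma\in G_F\cap\Omega\mid\gamma v=v'\}\leq C_\Omega .
$$
\end{lemm}
\begin{proof}
Write $G=\Omega_0\Gamma$ with $\Omega_0$ compact. The stabilizer of $v$ in $G_F$ is conjugate to~$\Gamma$, so it equals $g\Gamma g^{-1}$ for some $g\in\Omega_0$. If $\gamma_0,\gamma$ lie in the set above, then $g^{-1}\gamma_0^{-1}\gamma g$ lies in the finite set $\Gamma\cap\Omega_0^{-1}\Omega^{-1}\Omega\Omega_0$.
\end{proof}

\subsection{Hecke operators}

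Let $k$ be a $p$-adic field with uniformizer $\varpi$ and residue field of size~$q$. For a lattice $\Lambda\subset k^N$, let $S_i(\Lambda)$ be the set of lattices containing $\Lambda$ with index~$q^i$. We also write $S_i$ for the operator of summation over this set. Its size is a Gaussian binomial coefficient, which gives
\begin{equation}\label{e:size}
\#S_i(\Lambda)\leq 4q^{i(N-1)} .
\end{equation}
The same bound holds for sublattices. We use Tamagawa's identity~\cite{Ta} of formal power series,
\begin{equation}\label{e:mobius}
\Big(\sum_{i=0}^N(-1)^iq^{i(i-1)/2}T_i\,t^i\Big)\Big(\sum_{i\geq0}S_i\,t^i\Big)=1 .
\end{equation}
It holds because $\sum_i(-1)^iq^{i(i-1)/2}\binom ri_q=0$ for all $r\geq1$.

A function $f$ on lattices, with values in a Hilbert space, is an \emph{eigenfunction with parameter} $e=(e_0,\dots,e_N)$ if
$$
f(\varpi\Lambda)=f(\Lambda),\qquad T_if=q^{i(N-i)/2}e_if .
$$
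In that case~\eqref{e:mobius} gives
\begin{equation}\label{e:gen}
\sum_{i\geq0}q^{-i(N-1)/2}\,t^i\,S_if=\frac f{e(t)},\qquad e(t):=\sum_{i=0}^N(-1)^ie_it^i .
\end{equation}
Since $T_{i,p}^*=T_{N-i,p}$, the parameter at $p$ of a Hecke eigenfunction on $\Gamma\backslash G$ satisfies
\begin{equation}\label{e:sym}
e_0=e_N=1,\qquad |e_i|=|e_{N-i}| .
\end{equation}

\subsection{Hecke limits}

Consider the probability measures $\|\phi(x)\|^2dx$ on $\Gamma\backslash G$, where $\phi$ is a continuous normalized Hecke eigenfunction with values in a Hilbert space. We call the elements of the weak-* closure of this family \emph{Hecke limits}.

For $G=\PU(n,1)$, fix a unit covector $\zeta_0$ at the point $z_0\in\CH^n$ fixed by~$K$. Let $R\subset K$ be its stabilizer, so that $S^*M=\Gamma\backslash G/R$. Let $A\subset G$ be the one-parameter subgroup whose right action induces the geodesic flow. The centralizer of $A$ is~$AR$. The next lemma is a variant of the microlocal lifts in~\cite{Li,SV1}.

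\begin{lemm}\label{l:lift}
Let $\mu$ be a semiclassical measure of Hecke eigenfunctions $u_j$. Then its $R$-invariant lift $\tilde\mu$ to $\Gamma\backslash G$ is an $AR$-invariant Hecke limit.
\end{lemm}
\begin{proof}
Invariance under $A$ follows from the invariance of~$\mu$. Take a real function $b\in C_c^\infty(T^*\CH^n)$ supported near~$\zeta_0$, such that $\psi(g):=b(g\zeta_0)^2$ has integral 1 over~$G$. Quantize it by an operator with small compact support, and put
$$
\phi_j(g):=\Op_{h_j}(b)\big(u_j(g\,\bullet)\big)\in L^2(\CH^n).
$$
Hecke operators are finite sums of left translations, so $\phi_j$ is a Hecke eigenfunction on $\Gamma\backslash G$. By the product and adjoint rules, $\|\phi_j(g)\|^2$ is bounded uniformly in $j,g$ and converges to $\int_G\psi(g^{-1}g')\,d\tilde\mu(g')$. Therefore the probability measure
$$
f\mapsto\int_{\Gamma\backslash G}\int_G f(xy^{-1})\psi(y)\,dy\,d\tilde\mu(x)
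$$
is a Hecke limit. As the support of $b$ shrinks to $\zeta_0$, the support of $\psi$ shrinks to~$R$. Since $\tilde\mu$ is $R$-invariant, these measures converge to~$\tilde\mu$.
\end{proof}

\subsection{Recurrence}

Fix $p\in\cP$. Put $G_p:=\bG(F_p)$, $K_p:=\PGL_N(\cO_p)$, and $\Gamma_p:=G_F\cap G_pK^p$. Then $\Gamma_p$ is discrete in $G\times G_p$, and the space
$$
X_p:=\Gamma_p\backslash(G\times G_p)\qquad\text{satisfies}\qquad X_p/K_p=\Gamma\backslash G .
$$
A measure on $X_p$ is \emph{$G_p$-recurrent} if for each Borel set $B$ and almost every $x\in B$, the set $\{g\in G_p\mid xg\in B\}$ is unbounded. The next lemma follows the argument of~\cite[\S8]{Li}.

\begin{lemm}\label{l:rec}
The $K_p$-invariant lift $\mu_p$ to $X_p$ of a Hecke limit $\mu$ is $G_p$-recurrent.
\end{lemm}
\begin{proof}
1. Let $S_i^{\circ}(\Lambda)\subset S_i(\Lambda)$ consist of the lattices not containing $\varpi^{-1}\Lambda$. As $i$ varies, these represent each homothety class once. For an eigenfunction $f$, \eqref{e:gen} gives
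$$
q^{-i(N-1)/2}S_i^\circ f=c_if,\qquad\text{where}\quad
\sum_{i\geq0}c_it^i=\frac{1-q^{-N(N-1)/2}t^N}{e(t)} .
$$
By~\eqref{e:sym} the denominator has a root in the closed unit disk, while the numerator has none. Thus $\sum|c_i|^2=\infty$. The possible parameters lie in a compact set, so the partial sums diverge uniformly.

Let $\mathcal B_r$ be the operator of summation over the ball of radius $r$ in the building of~$G_p$. By Cauchy--Schwarz and~\eqref{e:size}, there exist $C_r\to\infty$ such that $\mathcal B_r\|\phi\|^2\geq C_r\|\phi\|^2$ pointwise for all Hecke eigenfunctions~$\phi$. Since $\mathcal B_r$ is self-adjoint, we get
\begin{equation}\label{e:rec}
\int\mathcal B_rf\,d\mu\geq C_r\int f\,d\mu
\end{equation}
for continuous $f\geq0$, and hence for Borel $f\geq0$.

\noindent 2. If $\mu_p$ is not recurrent, there exist a Borel set $B$ of positive measure and a compact set $\Omega_p\subset G_p$ such that $x,xg\in B$ implies $g\in\Omega_p$. Normalize Haar measure so that $K_p$ has volume~1, and put $f(x):=\int_{K_p}\mathbf 1_B(xg)\,dg$. Then
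$$
\mathcal B_rf(x)\leq\int_{G_p}\mathbf 1_B(xg)\,dg\leq\vol(\Omega_p).
$$
Now~\eqref{e:rec} gives $\mu_p(B)\leq\vol(\Omega_p)/C_r$ for all~$r$, a contradiction.
\end{proof}

\section{Classifying invariant measures on $\Gamma\backslash G$}\label{s:classify}

This section follows the strategy of~\cite{Li,SV2,SS2}. We use Ratner's theorem~\cite{Ra} in the following form. Let $U\subset G$ be a one-parameter unipotent subgroup. Then every ergodic $U$-invariant probability measure on $\Gamma\backslash G$ is the $H$-invariant measure on a closed orbit $\Gamma gH$, for some closed connected subgroup $H\supset U$. Moreover, only countably many groups $gHg^{-1}$ arise in this way (see also~\cite[Proposition~2.1]{DM}).

\subsection{Statement in the complex hyperbolic case}

Let $G=\PU(n,1)$. For a totally geodesic subspace $\Sigma\subset\CH^n$, define the closed set
$$
\cS(\Sigma):=\{g\in G\mid\text{the geodesic }gAz_0\text{ lies in }\Sigma\}.
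$$
This is the preimage of $S^*\Sigma$ in~$G$. We have $\gamma\cS(\Sigma)=\cS(\gamma\Sigma)$ and $\cS(\Sigma)\cap\cS(\Sigma')=\cS(\Sigma\cap\Sigma')$.

We call $\Sigma$ \emph{periodic} if $\dim\Sigma\geq 2$ and the stabilizer of $\Sigma$ in $\Gamma$ acts on it cocompactly. A periodic subspace is determined by this finitely generated group, so there are countably many of them.

\begin{theo}\label{t:classify}
Let $\mu$ be an $AR$-invariant Hecke limit such that
\begin{enumerate}
\item[(a)] almost every $A$-ergodic component of $\mu$ has positive entropy;
\item[(b)] $\mu(\cS(\Sigma))=0$ for every proper totally geodesic subspace $\Sigma\subset\CH^n$ which is complex or periodic.
\end{enumerate}
Then $\mu$ is the Haar measure.
\end{theo}

The main input is the following special case of a theorem of Einsiedler--Lindenstrauss.

\begin{prop}[{\cite[Theorem~1.1]{EL}}]\label{p:EL}
Let $\nu$ be an $AR$-invariant and $G_p$-recurrent probability measure on~$X_p$. Assume that almost every $A$-ergodic component of $\nu$ has positive entropy, and that almost every point has finite stabilizer in $AR\times G_p$. Then $\nu$ is a convex combination of homogeneous measures, each invariant under a finite index subgroup of a semisimple algebraic subgroup of $G$ of real rank one.
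\end{prop}

\subsection{Proof of Theorem~\ref{t:classify}}

1. We check that Proposition~\ref{p:EL} applies to~$\mu_p$. Recurrence is Lemma~\ref{l:rec}, and the entropy condition follows from~(a). Suppose that the point $\Gamma_p(g,g_p)$ has nontrivial stabilizer in $AR\times G_p$. Then $g^{-1}\gamma g\in AR$ for some $\gamma\in G_F\setminus\{1\}$. The geodesic $gAz_0$ is then either the axis of $\gamma$ or pointwise fixed by~$\gamma$. In both cases it lies in a proper complex subspace depending only on~$\gamma$. By~(b), such points form a null set.

Projecting to $\Gamma\backslash G$, we conclude that $\mu=\int\nu\,dm(\nu)$, where each $\nu$ is invariant under a connected noncompact simple subgroup of~$G$.

\noindent 2. Write $A=\{a_t=\exp(t\xi_0)\}$. Let $\mathcal C$ be the set of $A$-invariant probability measures which are also invariant under $\exp(\mathbb RY)$, for some unit eigenvector $Y$ of $\ad\xi_0$ with positive eigenvalue. This set is weak-* compact. We claim that $\mu$ is the barycenter of a probability measure on~$\mathcal C$.

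Let $\nu$ be invariant under a noncompact simple subgroup with Lie algebra~$\mathfrak l$. A parabolic subalgebra of $\Lie(G)$ cannot contain~$\mathfrak l$. Hence some $Y_0\in\mathfrak l$ has a nonzero component in a positive eigenspace of $\ad\xi_0$. Let $Y$ be its component with the largest eigenvalue~$\lambda$. The pushforward $\nu_t$ of $\nu$ under $x\mapsto xa_{-t}$ is invariant under the flow of $e^{-\lambda t}\Ad(a_t)Y_0$, and this vector converges to~$Y$ as $t\to\infty$. So all limit points of $\frac1T\int_0^T\nu_t\,dt$ lie in~$\mathcal C$.

Since $\mu$ is $A$-invariant, Fatou's lemma now gives for every real continuous~$f$
$$
\mu(f)=\int\frac1T\int_0^T\nu_t(f)\,dt\,dm(\nu)\leq\max_{\nu'\in\mathcal C}\nu'(f).
$$
By Hahn--Banach, $\mu$ lies in the closed convex hull of~$\mathcal C$, which proves the claim.

\noindent 3. It remains to show that $\nu\in\mathcal C$ is the Haar measure if $\nu(\cS(\Sigma))=0$ for all proper periodic~$\Sigma$. Let $U=\exp(\mathbb RY)$ preserve~$\nu$. Consider a closed orbit $\Gamma gH$ with $U\subset H\neq G$ and $H$ connected. Put $H':=gHg^{-1}$; then $\Gamma\cap H'$ is cocompact in~$H'$.

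The group $H'$ is noncompact, so it fixes no point of~$\CH^n$. It fixes no boundary point either. Otherwise $\Gamma\cap H'$, which has no parabolic elements, would be virtually cyclic. Then $H'$ would fix the two endpoints of its axis, which a nontrivial unipotent element cannot do. It follows from the structure of connected subgroups of $G$ (see~\cite[\S4]{CG}) that $H'$ acts transitively on a proper totally geodesic subspace $\Sigma$ of dimension at least~2. This subspace is periodic.

For each $g'\in gH$, the group $g'Ug'^{-1}$ preserves~$\Sigma$. Its only fixed point in the closure of $\CH^n$ is an endpoint of the geodesic $g'Az_0$, so this endpoint lies in $\partial\Sigma$. Thus in one time direction the $A$-orbit of $\Gamma g'$ approaches the compact set $\Gamma\backslash\Gamma\cS(\Sigma)$. By Poincar\'e recurrence, $\nu$-almost every point with this property already belongs to that set, which is null. As there are countably many~$\Sigma$, Ratner's theorem shows that almost every $U$-ergodic component of $\nu$ is the Haar measure.\qed

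\subsection{The higher rank case}

Now let $G=\PSL_N(\mathbb R)$, and let $A$ be the group of positive diagonal matrices. For $i\neq j$, let $L_{ij}$ be the copy of $\SL_2(\mathbb R)$ in rows and columns $i,j$, let $Z_{ij}$ be its centralizer, and put $A_{ij}:=A\cap Z_{ij}$.

We use a theorem of Einsiedler--Katok--Lindenstrauss~\cite[Theorem~2.1 and Proposition~3.1]{EKL}. Let $\nu$ be an ergodic $A$-invariant probability measure on $\Gamma\backslash G$ for which some element of $A$ has positive entropy. Then there exist $i\neq j$ such that either $\nu$ is $L_{ij}$-invariant, or almost every $A_{ij}$-ergodic component of $\nu$ is supported on a single $Z_{ij}$-orbit.

\begin{prop}\label{p:higher}
Let $\mu$ be an $A$-invariant probability measure on $\Gamma\backslash G$ such that
\begin{enumerate}
\item[(a)] some $a\in A$ has positive entropy on almost every $A$-ergodic component;
\item[(b)] $\mu\{g\in G\mid\Ad(g)\xi_0=\xi\}=0$ for all nonzero $\xi_0,\xi\in\Lie(G)$.
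\end{enumerate}
Then $\mu$ is the Haar measure.
\end{prop}
\begin{proof}
1. We first show that proper Zariski closed subsets of $G$ are null. Assume not, and take a minimal Zariski closed set $S\neq G$ of positive measure. By minimality, distinct translates $\gamma Sa$ with $\gamma\in\Gamma$, $a\in A$ intersect in null sets. Since $\mu$ is $\sigma$-finite, there are only countably many translates~$Sa$. As $A$ is connected, this forces $SA=S$.

Let $\Gamma_S$ be the stabilizer of $S$ in~$\Gamma$. Then $\mu$ induces a finite $A$-invariant measure on $\Gamma_S\backslash S$. Push it forward to $H\backslash G$, where $H\neq G$ is the Zariski closure of~$\Gamma_S$. By Chevalley's theorem, $H\backslash G$ embeds equivariantly in a projective space, in which every $A$-recurrent point is fixed. Hence $gAg^{-1}\subset H$ for almost every $g\in S$.

The group $H$ is defined over~$F$, so it is reductive because $\bG$ is anisotropic. It also has maximal rank. In type $A$, a proper reductive subalgebra of maximal rank has nontrivial center. Take $\xi\neq0$ in the center of $\Lie(H)$. For almost every $g\in S$, the matrix $\Ad(g)^{-1}\xi$ commutes with~$A$, so it is one of the finitely many diagonal matrices conjugate to~$\xi$. This contradicts~(b).

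\noindent 2. Suppose that an orbit $\Gamma gZ_{ij}$ carries an $A_{ij}$-invariant probability measure. Since $N\geq3$, the group $A_{ij}$ is noncompact, so $Z_{ij}$ carries no such measure and the orbit map is not injective. Thus there is $\gamma\in\Gamma\setminus\{1\}$ such that $gZ_{ij}$ lies in the proper Zariski closed set $\{g'\mid g'^{-1}\gamma g'\in Z_{ij}\}$. The union of these sets is null by Step~1. Therefore almost every $A$-ergodic component of $\mu$ is invariant under some~$L_{ij}$.

Let $\exp(\mathbb RY)\subset L_{ij}$ be unipotent. By Ratner's theorem, each of its ergodic measures other than the Haar measure is supported on a set $\{g\mid\Ad(g)Y\in\mathfrak h\}$, where $\mathfrak h$ runs over a countable family of proper subalgebras. These sets are proper and Zariski closed, so they are null as well.
\end{proof}

\section{From the local amplifier to Theorem~\ref{t:que}}\label{s:global}

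In this section $G$ is any of the groups in~\S\ref{s:setting}, unless stated otherwise.

\subsection{Statement of the key proposition}

Let $k$ be a $p$-adic field with $q$ odd, and let $\Lambda_0$ be a lattice in $V=k^N$. A \emph{wall group} for $\Lambda_0$ is a subgroup $H\subset\GL(V)$ of one of three types:
\begin{enumerate}
\item[(I)] $H=\GL(V_1)\times\GL(V_2)$, where $V=V_1\oplus V_2$ is a nontrivial splitting and $\Lambda_0=(\Lambda_0\cap V_1)\oplus(\Lambda_0\cap V_2)$;
\item[(II)] $H$ is the centralizer of a field $k'\subset\operatorname{End}(V)$, unramified of degree at least 2 over~$k$, whose ring of integers preserves~$\Lambda_0$;
\item[(III)] $H$ is the similitude group of a symmetric bilinear form for which $\Lambda_0$ is self-dual.
\end{enumerate}
Each of these contains the scalars. We call the orbit $\cW:=H\Lambda_0$ the \emph{wall}.

\begin{prop}\label{p:key}
For every wall group $H$ there exists an $H$-invariant function $w(\Lambda,\Lambda')\geq0$, defined for $\Lambda\in\cW$ and all lattices $\Lambda'$, which vanishes unless $\varpi^N\Lambda\subset\Lambda'\subset\varpi^{-N}\Lambda$ and has the following properties. First, with $C$ depending only on~$N$,
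\begin{align}
\label{e:key1}
\sum_{\Lambda'\in\cW}w(\Lambda_0,\Lambda')&\leq Cq^{-1/2},\\
\label{e:key2}
\sum_{\Lambda\in\cW}\sum_{\Lambda'}w(\Lambda_0,\Lambda')\,w(\Lambda,\Lambda')&\leq C .
\end{align}
Second, for each parameter $e$ satisfying~\eqref{e:sym} there is a function $\kappa$ with $|\kappa|\leq w(\Lambda_0,\bullet)$ such that every eigenfunction $f$ with parameter $e$ satisfies
\begin{equation}\label{e:key3}
f(\Lambda_0)=\sum_{\Lambda'}\kappa(\Lambda')f(\Lambda').
\end{equation}
\end{prop}

Summing over homothety classes in the variable~$\Lambda'$, we may regard $w$ and $\kappa$ as functions of classes. Since $H$ contains the scalars, \eqref{e:key1}--\eqref{e:key3} remain true with all sums taken over classes.

\subsection{Amplification}

For $B\subset G$ and $P\geq1$, define the set of \emph{returns}
$$
\cR(B,P):=\{\gamma\in G_F\mid\gamma B\cap B\neq\emptyset,\ \den(\gamma)\leq P^{8N}\}.
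$$
At a prime $p\in\cP$ we take $\Lambda_0:=\cO_p^N$, which represents the $p$-component of~$o$.

\begin{lemm}\label{l:amp}
Let $B$ be an open subset of a compact set $\Omega\subset G$. Let $\cQ\subset\cP$ consist of at least $P^{1/2}$ primes with norms in $[P^{1/2},P]$. Assume that for each $p\in\cQ$, the set $\cR(B,P)$ lies in the image of a wall group in $\PGL_N(F_p)$. Then every Hecke limit satisfies $\mu(B)\leq C_\Omega P^{-1/2}$.
\end{lemm}
\begin{proof}
1. Since $B$ is open, it suffices to bound $m:=\int_B\|\phi(g,o)\|^2dg$ for a normalized Hecke eigenfunction~$\phi$, viewed as a $G_F$-invariant function on $G\times\cV$. For $p\in\cQ$, let $w_p,\kappa_p$ be given by Proposition~\ref{p:key}, with the parameter of $\phi$ at~$p$. Regard $\kappa_p$ as a function on $\cV$ supported on $\cV_p\times\{o^p\}$, and let $\kappa$ be the average of $\kappa_p$ over $p\in\cQ$. By~\eqref{e:key3},
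$$
\phi(g,o)=\sum_{v\in\cV}\kappa(v)\phi(g,v)\qquad\text{for all }g\in G .
$$
Let $\Theta$ be the sum over $G_F$ of the translates of the function $\mathbf 1_B(g)\overline{\kappa(v)}\phi(g,o)$. Unfolding gives $\langle\phi,\Theta\rangle_{L^2(\Gamma\backslash G)}=m$. Unfolding and Cauchy--Schwarz give $\|\Theta\|^2\leq mI$, where
$$
I:=\sum_{\gamma B\cap B\neq\emptyset}\ \sum_{v\in\cV}|\kappa(v)\kappa(\gamma v)| .
$$
Thus $m\leq I$. Moreover, $I$ is at most the average over $p,p'\in\cQ$ of
$$
I_{p,p'}:=\sum_{\gamma B\cap B\neq\emptyset}\ \sum_{v\in\cV}|\kappa_p(v)\kappa_{p'}(\gamma v)| .
$$

\noindent 2. Suppose that $\gamma$ contributes to $I_{p,p'}$. Then it fixes $o$ away from $p,p'$. At each of these primes, the support property of $w$ shows that $\gamma$ has a lift $\tilde\gamma$ to $\GL_N$ with $\tilde\gamma^{\pm1}\Lambda_0\subset\varpi^{-2N}\Lambda_0$. By~\eqref{e:sl} we get $\den(\gamma)\leq(q_pq_{p'})^{4N}$. So $\gamma\in\cR(B,P)$, and $\gamma$ preserves the walls at $p$ and~$p'$.

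Let $p=p'$. Then $|\kappa_p(\gamma v)|\leq w_p(\gamma^{-1}o_p,v_p)$. By Lemma~\ref{l:count}, applied to $\Omega\Omega^{-1}$, each point of the wall equals $\gamma^{-1}o_p$ for a bounded number of contributing~$\gamma$. Hence $I_{p,p}\leq C_\Omega$ by~\eqref{e:key2}.

Let $p\neq p'$. Then a contributing $\gamma$ maps $v=(v_p,o_{p'},o^{p,p'})$ to $(o_p,v_{p'},o^{p,p'})$. Both $v_p=\gamma^{-1}o_p$ and $v_{p'}=\gamma o_{p'}$ lie on the respective walls. By Lemma~\ref{l:count}, each pair $(v_p,v_{p'})$ comes from a bounded number of~$\gamma$. Hence $I_{p,p'}\leq C_\Omega(q_pq_{p'})^{-1/2}$ by~\eqref{e:key1}.

Together these give $m\leq C_\Omega\big((\#\cQ)^{-1}+P^{-1/2}\big)$.
\end{proof}

\subsection{A polynomial nonconcentration bound}

We next show that returns which almost fix a vector in the Lie algebra lie in wall groups at most primes. The Diophantine step is of the kind used in~\cite{BL,SV2}.

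\begin{theo}\label{t:noncon}
Put $c:=1/(32ND)$. Let $B$ be an open subset of a compact set $\Omega\subset G$, let $\xi\in\Lie(G)$ be a unit vector, and let $\varepsilon>0$. Assume that
$$
|\Ad(\gamma)\xi-\xi|\leq\varepsilon\qquad\text{for all }\gamma\in\cR(B,\varepsilon^{-2c}).
$$
Then every Hecke limit satisfies $\mu(B)\leq C_\Omega\,\varepsilon^c$.
\end{theo}
\begin{proof}
1. We may assume that $\varepsilon$ is small. Put $P:=\varepsilon^{-2c}$, so that $P^{8ND}=\varepsilon^{-1/2}$. Fix a basis of~$\mathfrak g_{\mathbb Z}$ over $\mathbb Z$, and consider all rows of all matrices
$$
\den(\gamma)(\Ad(\gamma)-I),\qquad\gamma\in\cR(B,P).
$$
These are integer vectors of length at most $CP^{8N}$, whose pairing with $\xi$ is at most $CP^{8N}\varepsilon$ in absolute value. The determinant of any $D$ of them is therefore bounded by $CP^{8ND}\varepsilon<1$, so it vanishes. By Cramer's rule there exists
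$$
\beta\in\mathfrak g_{\mathbb Z}\setminus\{0\},\qquad|\beta|\leq CP^{8ND},\qquad\Ad(\gamma)\beta=\beta\quad\text{for all }\gamma\in\cR(B,P).
$$

\noindent 2. Since $\bG$ is anisotropic, $\beta$ is semisimple. Let $d$ be the product of the nonzero eigenvalues of $\ad\beta$ on $\mathfrak g\otimes_{\mathbb Q}\mathbb C$. It is a nonzero integer bounded by a fixed power of~$P$. Thus it is divisible by only a bounded number of primes of norm at least $P^{1/2}$. Let $\cQ$ be the set of primes in $\cP$ which have norm in $[P^{1/2},P]$ and do not divide~$d$. As $\cP$ has positive lower density, $\#\cQ\geq P^{1/2}$.

For $p\in\cQ$, the matrix $\beta\in\mathfrak{sl}_N(\cO_p)$ is semisimple and not scalar, and the differences of its distinct eigenvalues are units. So $\cO_p[\beta]$ has rank at least 2 and is a product of rings of integers of unramified extensions of~$F_p$. If there are several factors, an idempotent in $\cO_p[\beta]$ splits $\Lambda_0$, and the centralizer of $\beta$ lies in a wall group of type~(I). If there is one factor, the centralizer is a wall group of type~(II). It remains to apply Lemma~\ref{l:amp}.
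\end{proof}

\begin{corr}\label{c:entropy}
Let $\mu$ be a Hecke limit, $\Omega\subset G$ be compact, and $\xi_0\in\Lie(G)\setminus\{0\}$. Then there exists $C$ such that for all $g_0\in\Omega$ and $\varepsilon>0$
\begin{equation}\label{e:tube}
\mu\{g\in\Omega:|\Ad(g)\xi_0-\Ad(g_0)\xi_0|\leq\varepsilon\}\leq C\varepsilon^c .
\end{equation}
If $\ad\xi_0$ is diagonalizable over $\mathbb R$ and $\mu$ is invariant under $a:=\exp\xi_0$, then almost every $a$-ergodic component of $\mu$ has positive entropy.
\end{corr}
\begin{proof}
Let $B$ be a slightly larger open set than the one in~\eqref{e:tube}. If $\gamma B\cap B\neq\emptyset$, then $\gamma$ moves $\Ad(g_0)\xi_0$ by at most $C\varepsilon$. So~\eqref{e:tube} follows from Theorem~\ref{t:noncon}.

Next, take a small fixed $\delta>0$. Assume that the points $xa^t,ya^t\in\Gamma\backslash G$ are $\delta$-close for all integers $|t|\leq T$. Then $y=x\exp Y$, where $Y$ is small and its components in the nonzero eigenspaces of $\ad\xi_0$ are exponentially small in~$T$. Hence $|\Ad(\exp Y)\xi_0-\xi_0|$ is exponentially small. By~\eqref{e:tube} and the invariance of~$\mu$, there is $c'>0$ such that all Bowen balls of radius $\delta$ and length $T$ have measure at most $Ce^{-c'T}$.

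The same bound, with a different $C$, holds for the normalized restriction of $\mu$ to any invariant set of positive measure. By the Brin--Katok formula~\cite{BK}, each such restriction has entropy at least~$c'$. Therefore so does almost every ergodic component.
\end{proof}

\subsection{Totally geodesic subspaces}

Let $G=\PU(n,1)$. Recall that a totally geodesic subspace of $\CH^n$ is complex or totally real~\cite[\S3.1.11]{Go}. So a proper one either lies in a proper complex subspace or is totally real of dimension~$n$. The induction below goes back to~\cite{RS,SS1}.

\begin{prop}\label{p:geodesic}
Every Hecke limit $\mu$ satisfies condition~(b) of Theorem~\ref{t:classify}.
\end{prop}
\begin{proof}
1. We begin with a reduction. Assume that
\begin{equation}\label{e:overlap}
\mu(\cS(\Sigma\cap\gamma\Sigma))=0\qquad\text{for all }\gamma\in G_F\text{ with }\gamma\Sigma\neq\Sigma .
\end{equation}
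Then it is enough to show that $\mu(Z)=0$ for every compact set $Z\subset\cS(\Sigma)$ disjoint from all the null sets in~\eqref{e:overlap}. For such a set, $\gamma Z\cap Z\neq\emptyset$ implies $\gamma\Sigma=\Sigma$. Fix a compact neighborhood $\Omega$ of~$Z$. For each $P$ the set $\cR(\Omega,P)$ is finite. So there is an open set $B_P$ with $Z\subset B_P\subset\Omega$ such that
\begin{equation}\label{e:stab}
\gamma\Sigma=\Sigma\qquad\text{for all }\gamma\in\cR(B_P,P).
\end{equation}

\noindent 2. Let $\Sigma$ be complex. We argue by induction on its dimension. If $\Sigma$ is empty or a point, then $\cS(\Sigma)$ is empty. Otherwise~\eqref{e:overlap} holds by the inductive hypothesis. The subspace $\Sigma$ comes from a proper nondegenerate subspace $W\subset\mathbb C^{n,1}$. Its stabilizer fixes the traceless part of $i\pr_W$, which is a nonzero element of $\Lie(G)$. By~\eqref{e:stab} and Theorem~\ref{t:noncon}, we have $\mu(Z)\leq C_\Omega P^{-1/2}$ for all~$P$. Thus $\mu(Z)=0$.

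\noindent 3. It remains to consider a periodic totally real subspace $\Sigma$ of dimension~$n$. Its proper totally geodesic subspaces lie in proper complex subspaces, so~\eqref{e:overlap} holds by Step~2.

The Lie algebra $\mathfrak h\simeq\mathfrak{so}(n,1)$ of the stabilizer of $\Sigma$ is defined over~$F$, by the Borel density theorem. Let $\theta$ be equal to $1$ on $\mathfrak h$ and to $-1$ on its complement with respect to the Killing form. Then $\theta$ is an automorphism of $\mathfrak g$ defined over~$F$. It commutes with the stabilizer of~$\Sigma$, and over an algebraically closed field it is conjugate to $Y\mapsto-Y^T$.

For all but finitely many $p\in\cP$, the map $\theta$ preserves $\mathfrak{sl}_N(\cO_p)$. Then $\theta(Y)=-J^{-1}Y^TJ$ for a symmetric matrix $J\in\GL_N(\cO_p)$, and the elements commuting with $\theta$ are similitudes of~$J$. By~\eqref{e:stab}, the set $\cR(B_P,P)$ lies in the image of a wall group of type~(III) at each of these primes. Lemma~\ref{l:amp} gives $\mu(Z)\leq C_\Omega P^{-1/2}$ for all large~$P$, so $\mu(Z)=0$.
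\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{t:que}]
Let $\mu$ be a semiclassical measure of Hecke eigenfunctions. By Lemma~\ref{l:lift}, its lift $\tilde\mu$ is an $AR$-invariant Hecke limit. It satisfies condition~(a) of Theorem~\ref{t:classify} by Corollary~\ref{c:entropy}, and condition~(b) by Proposition~\ref{p:geodesic}. So $\tilde\mu$ is the Haar measure and $\mu$ is the Liouville measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:higher}]
We use the lift of Silberman--Venkatesh~\cite[Theorem~1.6]{SV1}. Under the regularity assumption, it provides, along a subsequence of any given subsequence, normalized Hecke eigenfunctions $\phi_j$ on $\Gamma\backslash G$ with the following property: the measures $|\phi_j|^2dx$ converge to an $A$-invariant measure~$\mu$, whose pushforward to $M$ is the limit of $|u_j|^2\,d\vol_g$. Then $\mu$ is a Hecke limit. By Corollary~\ref{c:entropy} it satisfies both conditions of Proposition~\ref{p:higher}, so it is the Haar measure.
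\end{proof}

\section{The local amplifier}\label{s:local}

This section proves Proposition~\ref{p:key}. The plan is as follows.
\begin{itemize}
\item By~\eqref{e:sym}, we may choose an index $j$ such that
\begin{equation}\label{e:j}
N/2\leq j\leq N,\qquad|e_j|=\max_i|e_i|\geq1 .
\end{equation}
We look for a relation in which $f(\Lambda_0)$ has coefficient $e_j$, and every other coefficient is one of the $e_i$ times a known weight. After division by~$e_j$, the size of the parameter plays no role.
\item For types (II) and (III) the wall is thin, and~\eqref{e:gen} already gives such a relation.
\item For type (I), too many superlattices of $\Lambda_0$ lie on the wall. Factoring them out expresses a Hecke operator $T_j'$ of $\GL(V_2)$ through the values of $f$ at $\Lambda_0$ and at lattices leaving the wall. This is a lattice counting form of the unfolding of the standard $L$-function along a subgroup, as in Murase--Sugano~\cite{MS}.
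\item The operator $T_j'$ may be very large. However, it is also a sum over sublattices of a neighboring point of the wall, so the dual factorization computes it a second time. Equating the two expressions eliminates~$T'_j$. Because $j\geq N/2$, the second expression enters with a factor of at most $q^{-1/2}$.
\end{itemize}
Below, $C$ denotes constants depending only on~$N$.

\subsection{Thin walls}

Let $H$ have type (II) or~(III). The coefficient of $t^j$ in the product of~\eqref{e:gen} with $e(t)$ gives
$$
\sum_{i=0}^j(-1)^ie_{j-i}\,q^{-i(N-1)/2}S_if=0 .
$$
Solve for the term $i=0$. By~\eqref{e:j}, we get~\eqref{e:key3} with $|\kappa|\leq w(\Lambda_0,\bullet)$, where
$$
w(\Lambda,\Lambda'):=\sum_{i=1}^Nq^{-i(N-1)/2}\,\mathbf 1_{S_i(\Lambda)}(\Lambda').
$$
For a lattice $\Lambda$, define $d_\pm$ and $\delta(\Lambda)$ by
$$
q^{d_+}:=[\Lambda_0+\Lambda:\Lambda_0],\qquad q^{d_-}:=[\Lambda_0+\Lambda:\Lambda],\qquad\delta(\Lambda):=d_++d_- .
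$$

\begin{lemm}\label{l:thin}
For $0\leq r\leq2N$ we have $\#\{\Lambda\in\cW\mid\delta(\Lambda)=r\}\leq Cq^{r(N-2)/2}$.
\end{lemm}
\begin{proof}
For type (II), the lattices $\Lambda$ and $\Lambda_0+\Lambda$ are modules of rank $N'\leq N/2$ over the ring of integers of~$k'$. By~\eqref{e:size} over~$k'$, there are at most $4q^{d_+(N'-1)}$ choices for $\Lambda_0+\Lambda$. After that there are at most $4q^{d_-(N'-1)}$ choices for~$\Lambda$.

For type (III), the identity component of $H$ is an unramified reductive group acting transitively on~$\cW$, and the stabilizer of $\Lambda_0$ is hyperspecial. By the Cartan decomposition, its orbits on $\cW$ are indexed by dominant cocharacters~$\lambda$. The orbit of $\lambda$ has at most $Cq^{\langle2\rho,\lambda\rangle}$ elements, where $2\rho$ is the sum of the positive absolute roots (see~\cite[\S3.2]{Mac}). If $\lambda_1\geq\dots\geq\lambda_N$ are the weights of $\lambda$ on~$V$, then $\delta=\sum|\lambda_i|$ on this orbit and
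$$
\langle2\rho,\lambda\rangle=\sum_{i\leq N/2}(N-2i)\frac{\lambda_i-\lambda_{N+1-i}}2\leq\frac{N-2}2\sum_{i=1}^N|\lambda_i| .
$$
Only boundedly many $\lambda$ have $\sum|\lambda_i|\leq 2N$, which finishes the proof.
\end{proof}

A lattice in $S_i(\Lambda_0)$ has $\delta=i$. So Lemma~\ref{l:thin} bounds the left-hand side of~\eqref{e:key1} by $C\sum_{i=1}^Nq^{-i/2}$.

Next, fix $\Lambda\in\cW$. A lattice containing $\Lambda_0+\Lambda$ with index $q^l$ lies in $S_{d_++l}(\Lambda_0)$ and in $S_{d_-+l}(\Lambda)$, and there are at most $4q^{l(N-1)}$ of them. Hence
$$
\sum_{\Lambda'}w(\Lambda_0,\Lambda')w(\Lambda,\Lambda')\leq Cq^{-\delta(\Lambda)(N-1)/2},
$$
and this sum vanishes if $\delta(\Lambda)>2N$. Summing over $\Lambda\in\cW$ and using Lemma~\ref{l:thin} gives~\eqref{e:key2}.

\subsection{Split walls: the reproducing formula}

Let $H$ have type~(I), with
$$
\ell:=\dim V_1\ \leq\ m:=\dim V_2,\qquad\ell+m=N .
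$$
The wall consists of all lattices of the form $\Lambda=\Lambda_1\oplus\Lambda_2$ with $\Lambda_i\subset V_i$. Denote by $\pr_1,\pr_2$ the projections onto $V_1,V_2$. For $\Lambda\in\cW$, define
\begin{align*}
E_i(\Lambda)&:=\{\Lambda'\supset\Lambda\mid[\Lambda':\Lambda]=q^i,\ \Lambda'\cap V_2=\Lambda_2\},\\
E_i^\vee(\Lambda)&:=\{\Lambda'\subset\Lambda\mid[\Lambda:\Lambda']=q^i,\ \pr_2\Lambda'=\Lambda_2\}.
\end{align*}
Let $\widehat E_if(\Lambda)$ and $\widehat E_i^\vee f(\Lambda)$ be the sums of $f$ over these sets, multiplied by $q^{-i(N-1)/2}$. Note that $\widehat E_0f=\widehat E_0^\vee f=f$. Finally, put
$$
\Lambda^+:=\Lambda_1\oplus\varpi^{-1}\Lambda_2 .
$$

\begin{lemm}\label{l:identity}
Let $f$ be an eigenfunction with parameter~$e$. Then for $\Lambda\in\cW$ and $0\leq j\leq N$
\begin{equation}\label{e:identity}
\sum_{i=0}^j(-1)^ie_{j-i}\,\widehat E_if(\Lambda)
=q^{\ell(m-2j)/2}\sum_{i=0}^{m-j}(-1)^ie_{\ell+j+i}\,\widehat E_i^\vee f(\Lambda^+),
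\end{equation}
where the sum on the right is empty if $j>m$.
\end{lemm}
\begin{proof}
1. Let $T_i',S_i'$ be the operators $T_i,S_i$ for the space~$V_2$. They act on functions on $\cW$ through the variable~$\Lambda_2$, and $T_i'=0$ for $i>m$.

Every lattice $\Lambda'\supset\Lambda$ lies in exactly one of the sets $E_i(\Lambda_1\oplus\Lambda_2')$ with $\Lambda_2'\supset\Lambda_2$, namely the one with $\Lambda_2'=\Lambda'\cap V_2$. Therefore on $\cW$ we have
$$
\sum_{i\geq0}q^{-i(N-1)/2}t^iS_if=\Big(\sum_{i\geq0}q^{-i(N-1)/2}t^iS_i'\Big)\Big(\sum_{i\geq0}t^i\widehat E_if\Big).
$$
The left-hand side equals $f/e(t)$ by~\eqref{e:gen}. Invert the first factor on the right using~\eqref{e:mobius} for~$V_2$. Since $i(i-1)-i(N-1)=-i(N-i)$, this gives
$$
e(t)\sum_{i\geq0}t^i\widehat E_if=\sum_{i=0}^m(-1)^iq^{-i(N-i)/2}\,t^i\,T_i'f .
$$
Comparing the coefficients of~$t^j$, we get
\begin{equation}\label{e:up}
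\sum_{i=0}^j(-1)^ie_{j-i}\,\widehat E_if=q^{-j(N-j)/2}\,T_j'f .
\end{equation}
This proves~\eqref{e:identity} for $j>m$.

\noindent 2. We now reverse all inclusions. Let $T_i^\vee$ be the sum over lattices between $\varpi\Lambda$ and $\Lambda$ of index $q^i$ in~$\Lambda$, and let $T_i'^{\,\vee}$ be its analog for~$V_2$. Since $f$ is invariant under scaling,
$$
T_i^\vee f=T_{N-i}f=q^{i(N-i)/2}e_{N-i}f .
$$
Every lattice $\Lambda'\subset\Lambda$ lies in exactly one of the sets $E_i^\vee(\Lambda_1\oplus\Lambda_2')$ with $\Lambda_2'\subset\Lambda_2$, namely the one with $\Lambda_2'=\pr_2\Lambda'$. The argument of Step~1 then gives, for $0\leq r\leq m$,
\begin{equation}\label{e:down}
\sum_{i=0}^r(-1)^ie_{N-r+i}\,\widehat E_i^\vee f=q^{-r(N-r)/2}\,T_r'^{\,\vee}f .
\end{equation}

\noindent 3. Let $j\leq m$. A lattice between $\Lambda_2$ and $\varpi^{-1}\Lambda_2$ contains the first with index $q^j$ if and only if it has index $q^{m-j}$ in the second. Thus
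$$
T_j'f(\Lambda)=T_{m-j}'^{\,\vee}f(\Lambda^+).
$$
Combine~\eqref{e:up} at $\Lambda$ with~\eqref{e:down} at $\Lambda^+$ for $r=m-j$. Since $N-r=\ell+j$ and
$$
(m-j)(\ell+j)-j(N-j)=\ell(m-2j),
$$
we obtain~\eqref{e:identity}.
\end{proof}

Take $j$ as in~\eqref{e:j}. Then $2j\geq\ell+m$, so
$$
q^{\ell(m-2j)/2}\leq q^{-\ell^2/2}\leq q^{-1/2}.
$$
Solve~\eqref{e:identity} for the term $e_jf(\Lambda_0)$. This gives~\eqref{e:key3} with $|\kappa|\leq w(\Lambda_0,\bullet)$, where
\begin{equation}\label{e:w}
w(\Lambda,\Lambda'):=\sum_{i=1}^Nq^{-i(N-1)/2}\mathbf 1_{E_i(\Lambda)}(\Lambda')
+q^{-1/2}\sum_{i=0}^Nq^{-i(N-1)/2}\mathbf 1_{E_i^\vee(\Lambda^+)}(\Lambda').
\end{equation}
This function is $H$-invariant and has the required support.

\subsection{Split walls: end of the proof}

It remains to prove~\eqref{e:key1} and~\eqref{e:key2} for~\eqref{e:w}. Define the \emph{depth} $d=d(\Lambda')$ of a lattice by
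$$
q^d:=[\Lambda':(\Lambda'\cap V_1)\oplus(\Lambda'\cap V_2)]=[\pr_1\Lambda'\oplus\pr_2\Lambda':\Lambda'] .
$$
The two indices agree, since both equal $[\pr_1\Lambda':\Lambda'\cap V_1]$. The wall is the set of lattices of depth~0.

Suppose that $\Lambda'\in E_i(\Lambda)$ has depth~$d$. Then $d\leq i$, the lattice $\Lambda'\cap V_1$ contains $\Lambda_1$ with index $q^{i-d}$, and $\Lambda'$ contains $(\Lambda'\cap V_1)\oplus\Lambda_2$ with index~$q^d$. So~\eqref{e:size}, in dimensions $\ell$ and~$N$, gives
\begin{align}
\label{e:c1}
\#\{\Lambda'\in E_i(\Lambda)\mid d(\Lambda')=d\}&\leq16\,q^{(i-d)(\ell-1)+d(N-1)},\\
\label{e:c2}
\#\{\Lambda\in\cW\mid\Lambda'\in E_i(\Lambda)\}&\leq4\,q^{(i-d(\Lambda'))(\ell-1)} .
\end{align}
In~\eqref{e:c2} we used that $\Lambda_2=\Lambda'\cap V_2$ is determined by~$\Lambda'$. The same bounds hold for $E_i^\vee$, with projections in place of intersections.

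Since $\ell\leq N/2$, we have $\ell-1-(N-1)/2\leq-1/2$. Thus~\eqref{e:c1} implies
\begin{equation}\label{e:c3}
q^{-i(N-1)/2}\,\#\{\Lambda'\in E_i(\Lambda)\mid d(\Lambda')=d\}\leq16\,q^{d(N-1)/2}\,q^{-(i-d)/2},
\end{equation}
and likewise for~$E_i^\vee$. Take $d=0$. The first sum in~\eqref{e:w} has $i\geq1$, and the second has the prefactor $q^{-1/2}$, so we get~\eqref{e:key1}.

For general $d$, \eqref{e:c3} gives the first bound below. The second follows from~\eqref{e:c2} and the fact that $\Lambda\mapsto\Lambda^+$ is a bijection of~$\cW$:
$$
\sum_{d(\Lambda')=d}w(\Lambda_0,\Lambda')\leq Cq^{d(N-1)/2},\qquad
\sum_{\Lambda\in\cW}w(\Lambda,\Lambda')\leq Cq^{-d(\Lambda')(N-1)/2}.
$$
Multiplying these bounds and summing over $0\leq d\leq N$ gives~\eqref{e:key2}. This completes the proof of Proposition~\ref{p:key}, and with it of Theorems~\ref{t:base}--\ref{t:higher}.

\end{document}
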